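# The Reeh–Schlieder theorem without analyticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every smooth globally hyperbolic spacetime the Klein–Gordon field has pure quasifree Hadamard states that are cyclic for the fields in every nonempty open set. This property is generic among Hadamard states, also for the Dirac field. This answers questions raised by Sanders in 2008. We prove an analogous theorem for possibly interacting Wightman fields with a microlocal spectrum condition and a nontrivial scaling limit. No analyticity or symmetry is assumed. By contrast, we show that the timelike tube theorem fails for the free scalar field on a smooth spacetime, which answers a question of Strohmaier and Witten.

## 1. Introduction

A state of a quantum field has the (full) *Reeh–Schlieder property* if the fields in every nonempty open region generate a dense subspace from its GNS vector. This property underlies entanglement and modular theory in quantum field theory. Reeh and Schlieder [1] proved it for the Minkowski vacuum. Wald [2] expected similar correlations "for essentially all states and over essentially all regions in any curved spacetime".

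The physically admissible states in curved spacetime are the Hadamard states or, for interacting fields, the states with a microlocal spectrum condition [3, 4]. The best previous results are as follows.

- **Stationary spacetimes.** Ground and KMS states of linear fields are Reeh–Schlieder (Strohmaier [6], extending Verch [5]).
- **Real analytic spacetimes.** An analytic microlocal spectrum condition implies the property (Strohmaier, Verch and Wollenberg [7]; see also [9]). Gérard and Wrochna [8] constructed pure Klein–Gordon states satisfying that condition when there is an analytic Cauchy surface.
- **General smooth spacetimes.** Sanders [10, 11] constructed Hadamard states that are cyclic for *one prescribed region*, and Dappiaggi [12] extended this to higher spin. For noncompact Cauchy surfaces Sanders also found states that are cyclic for all regions, but these need not be Hadamard.

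Sanders left open whether Hadamard states with the full Reeh–Schlieder property exist in general [10, Ch. 6], and how many there are [11]. We answer both questions. We give Hadamard states the topology of $C^\infty$ convergence of the normal-ordered $n$-point functions (§3.1).

**Theorem A.** *Let $M$ be any smooth globally hyperbolic spacetime. Consider the Klein–Gordon field with any smooth real potential or, if $M$ is four-dimensional with a spin structure, the Dirac field. The Reeh–Schlieder states form a dense $G_\delta$ in each of the following Polish spaces:*

1. *all Hadamard states;*
2. *quasifree Hadamard states;*
3. *pure quasifree Hadamard states.*

*In particular, the Klein–Gordon field has a pure quasifree Hadamard state with the Reeh–Schlieder property, and the Dirac field has a quasifree one.*

The next theorem needs no field equation or commutation relation. Its hypotheses are defined in §4.

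**Theorem B.** *Let a Wightman field on a smooth spacetime satisfy the microlocal spectrum condition (M), the scaling limit condition (S) and the finite order condition (F). Let $\Gamma_n$ be closed cones containing the wave front sets of the $n$-point functions of all vectors in the polynomial domain. Then a dense set of vectors in the Hilbert space define Reeh–Schlieder states whose $n$-point functions have wave front sets in $\Gamma_n$.*

On analytic spacetimes, the unique continuation argument behind the Reeh–Schlieder theorem also proves the Borchers–Araki *timelike tube theorem* [9]. It says that the von Neumann algebra of an open set $O$ equals that of its timelike envelope. The envelope is swept out by deforming timelike curves in $O$ through timelike curves with fixed endpoints.

Strohmaier and Witten [9] asked whether this theorem holds for the Klein–Gordon field on smooth spacetimes. They noted that the counterexample to unique continuation of Alinhac and Baouendi [13] uses a complex potential, and that none was known for the wave operator of a metric.

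**Theorem C.** *For every $m\ge0$ there are a smooth globally hyperbolic metric $g$ on $\mathbb R^4_{t,x,y,z}$ and a real $u\in C^\infty(\mathbb R^4)$ with*
$$(\Box_g+m^2)u=0,\qquad \operatorname{supp}u=\{x\ge0\}.$$
*The metric is Minkowskian for $x\le 0$ and can be chosen arbitrarily close to the Minkowski metric in any given $C^n$ norm. The timelike tube theorem fails for this Klein–Gordon field in every representation of its Weyl algebra.*

**The idea behind Theorems A and B.** Smear the field in $O$ with a normalized wave packet of large negative frequency $\lambda$, and call the result $a_\lambda$. The spectrum condition gives $a_\lambda\psi=O(\lambda^{-\infty})$, while $a_\lambda a_\lambda^*\approx1$. For any target vector $\varphi$,
$$\psi_\lambda=\psi+\lambda^{-N}a_\lambda^*\varphi\qquad\text{satisfies}\qquad \lambda^Na_\lambda\psi_\lambda\approx\varphi .$$
In any one smoothness seminorm, $a_\lambda^*\varphi$ grows only polynomially. So $\psi_\lambda$ is close to $\psi$ in that seminorm when $N$ is large. This gap between polynomial growth and rapid decay replaces analytic continuation, and Baire's theorem then treats all regions at once.

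Category arguments for cyclic vectors go back to Dixmier and Maréchal [14]. Sanders [10] suggested looking for one in a topology finer than the Hilbert norm. Asymptotically annihilating families of test functions appear, in the analytic category, in [9].

## 2. Setting

Let $M$ be a smooth, second countable, time-oriented Lorentzian manifold. Let $V^+\subset T^*M\setminus0$ be the set of future causal covectors, and put $V^-=-V^+$. We use only that these are disjoint closed cones.

Let $E\to M$ be a complex vector bundle of finite rank with a conjugation $f\mapsto\bar f$. Put $\mathcal D(O)=C_0^\infty(O;E)$ and $\mathcal D=\mathcal D(M)$. The Borchers–Uhlmann algebra is
$$\mathcal U=\bigoplus_{n\ge0}C_0^\infty(M^n;E^{\boxtimes n}),$$
with product $\otimes$ and involution $(f_1\otimes\dots\otimes f_n)^*=\bar f_n\otimes\dots\otimes\bar f_1$. Let $\mathcal A(O)$ be the unital subalgebra generated by $\mathcal D(O)$.

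Fix a compact exhaustion $(K_r)$ of $M$. The elements of degree at most $r$ supported in powers of $K_r$ form a Fréchet space $\mathcal U_r$, with increasing $C^m$ norms $\|\cdot\|_m$.

A *state* $\omega=(\omega_n)$ is a normalized positive functional on $\mathcal U$ that is continuous on each $\mathcal U_r$. We write $(\mathcal H,\pi,\Omega)$ for its GNS triple, $D_0=\pi(\mathcal U)\Omega$ for the polynomial domain, and $\Phi(f)=\pi(f)$. For each $r$ there are $C,m$ with
$$\|\pi(A)\Omega\|\le C\|A\|_m\qquad(A\in\mathcal U_r).\tag{2.1}$$
In particular $\mathcal H$ is separable. The state is *Reeh–Schlieder* if $\pi(\mathcal A(O))\Omega$ is dense for every nonempty open $O$.

The wave front set of a Hilbert space valued distribution $v$ is defined as usual, through the decay of $\|v(\chi e^{-i\eta\cdot x}\mathsf e)\|$. Here $\chi$ is a cutoff in a chart and $\mathsf e$ runs through a local frame. We use two standard facts; see [7] and [10, App. A].

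**(W1)** If $C$ is a closed cone and $\operatorname{supp}\chi\times C$ misses $\mathrm{WF}(v)$, then $\|v(\chi e^{-i\eta\cdot x}\mathsf e)\|$ decays rapidly for $\eta\in C$.

**(W2)** The bidistribution $\langle v(\bar f),v(g)\rangle$ has wave front set in $(-\mathrm{WF}(v)\cup0)\times(\mathrm{WF}(v)\cup0)$. This wave front set contains $(x,-\xi;x,\xi)$ exactly when $(x,\xi)\in \mathrm{WF}(v)$.

Given scales $\lambda_j\to\infty$, a sequence is *tempered* if each of its seminorms is bounded by some power of $\lambda_j$. It is *negligible* if each seminorm is $O(\lambda_j^{-N})$ for every $N$. For test sections, both notions include having a common compact support.

## 3. Linear fields

### 3.1 The space of Hadamard states

A *linear field* consists of:

- a sign $s$, equal to $+1$ for bosons and $-1$ for fermions;
- a Hermitian form $\gamma$ on $\mathcal D$, antilinear in the first slot and with distributional kernel, such that $\gamma(\bar f,\bar g)=-s\gamma(g,f)$;
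- a subspace $\mathcal N\subset\ker\gamma$.

Its states are the states on $\mathcal U$ for which
$$\Phi(\bar f)\Phi(g)-s\,\Phi(g)\Phi(\bar f)=\gamma(f,g)1,\qquad \Phi|_{\mathcal N}=0.\tag{3.1}$$
We assume:

**(L1)** $\gamma(h,\cdot)$ is smooth for every $h\in\mathcal D$.

**(L2)** There is no nonempty open $O$ such that $\gamma$ is smooth on $O\times O$.

For the Klein–Gordon field, $\gamma(f,g)=i\Delta(\bar f,g)$, where $\Delta$ is the causal propagator. For the Dirac field, $E$ is the sum of the spinor and cospinor bundles, the conjugation is the Dirac adjoint, and $\gamma$ is given by the Dirac causal propagator [10, §4.2]. In both cases $\mathcal N$ is the range of the differential operator. Condition (L1) holds because the propagator maps test sections to smooth solutions. Condition (L2) holds because its Cauchy data on any spacelike Cauchy surface contain a nonzero multiple of a delta function.

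A state of the field is *Hadamard* if $\mathrm{WF}(\Phi(\cdot)\Omega)\subset V^+$. For the two examples this is equivalent to the usual definition; see [3], [7] and [10, §4.2.2].

Fix a Hadamard state, with two-point function $w$. For any state $\omega$ of the field, define the normal-ordered functions $u_n^\omega$ recursively by $u_0^\omega=1$ and
$$\omega_n(f_1,\dots,f_n)=\sum_P\epsilon_P\prod_{(a<b)\in P}w(f_a,f_b)\;u^\omega_{n-2|P|}\big((f_c)_{c\text{ unpaired}}\big).\tag{3.2}$$
Here $P$ runs over all sets of disjoint pairs in $\{1,\dots,n\}$. For bosons $\epsilon_P=1$. For fermions it is the sign of the permutation that moves the pairs to the front.

If (3.2) also holds with $w+\rho$ and $u'_k$ in place of $w$ and $u^\omega_k$, then multiplying out gives
$$u_n^\omega(f_1,\dots,f_n)=\sum_P\epsilon_P\prod_{(a<b)\in P}\rho(f_a,f_b)\;u'_{n-2|P|}\big((f_c)_{c\text{ unpaired}}\big).\tag{3.3}$$

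The first part of the next lemma is a version of a result of Sanders [10, §3.1.2], and we follow his argument.

**Lemma 3.1.** *(i) A state $\omega$ of the field is Hadamard if and only if all $u_n^\omega$ are smooth.*

*(ii) The distributions $w(h,\cdot)$, $w(\cdot,h)$ and $\gamma(h,\cdot)$ are smooth, and they depend continuously in $C^\infty$ on $h\in\mathcal D$.*

*Proof.* (i) If $u_2^\omega$ is smooth, then $\mathrm{WF}(\omega_2)=\mathrm{WF}(w)$, so $\omega$ is Hadamard by (W2).

Conversely, let $\omega$ be Hadamard. Exchanging two adjacent arguments multiplies $u_n^\omega$ by $s$. This follows by induction from (3.1) and (3.2), since the terms pairing those two arguments account exactly for the (anti)commutator.

Call a distribution on $M^n$ *ordered* if $\xi_1\in V^-\cup0$ and $\xi_n\in V^+\cup0$ on its wave front set. We have
$$|\omega(F\otimes f)|\le\|\pi(F^*)\Omega\|\,\|\Phi(f)\Omega\|,$$
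and a similar bound for the first variable. With (2.1), these show that $\omega_n$ is ordered. The same applies to $w$.

Suppose $u_k^\omega$ is smooth for $k<n$. Then every term of (3.2) with $P\neq\emptyset$ is ordered, so $u_n^\omega$ is ordered. By symmetry, every component $\xi_i$ of a point of its wave front set lies in $(V^+\cup0)\cap(V^-\cup0)=0$. Hence $u_n^\omega$ is smooth.

(ii) We have $\mathrm{WF}(w(h,\cdot))\subset V^+$ and $\mathrm{WF}(w(\cdot,h))\subset V^-$. Since $w(h,\cdot)-s\,w(\cdot,h)=\gamma(\bar h,\cdot)$ is smooth, both sets are empty. Continuity follows from the closed graph theorem. ∎

Let $\mathrm{Had}$ be the set of Hadamard states, topologized by the embedding $\omega\mapsto(u_n^\omega)_n$ into the product of the spaces of smooth sections. By (3.3) the topology does not depend on $w$. On quasifree states it is $C^\infty$ convergence of differences of two-point functions.

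Each evaluation $\omega\mapsto\omega(A)$ is continuous. Positivity and the relations (3.1) pass to pointwise limits, so the image of the embedding is closed. Thus $\mathrm{Had}$ is Polish.

A *finite rank Bogoliubov map* is a bijection of $\mathcal D$ that preserves $\gamma$, commutes with conjugation, and has the form
$$T=1+\sum_{k,l}c_{kl}\,\gamma(b_l,\cdot)\,b_k$$
with finitely many $b_k\in\mathcal D$. It fixes $\mathcal N$ pointwise. The maps $T^{\otimes n}$ define a $*$-automorphism $\alpha_T$ of $\mathcal U$, and $\omega_T=\omega\circ\alpha_T$ is again a state of the field. If $\omega$ is Hadamard, Lemma 3.1 shows that $(\omega_T)_2-\omega_2$ is smooth, so $\omega_T$ is Hadamard.

**Theorem 3.2.** *Consider a linear field satisfying (L1) and (L2). Let $\mathscr S\subset\mathrm{Had}$ be a $G_\delta$ set that is invariant under finite rank Bogoliubov maps. Then the Reeh–Schlieder states form a dense $G_\delta$ in $\mathscr S$.*

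### 3.2 The perturbation

**Lemma 3.3.** *Let $\omega$ be Hadamard and let $O$ be nonempty and open. There are scales $\lambda_j\to\infty$ and a tempered sequence $f_j\in\mathcal D(O)$ such that $\gamma(f_j,f_j)=-s$ and the sequences*
$$\Phi(f_j)\Omega,\qquad \gamma(\bar f_j,f_j),\qquad \gamma(h,f_j)\quad(h\in\mathcal D\text{ fixed})$$
*are negligible.*

*Proof.* Put $v=\Phi(\cdot)\Omega$. By (L2), (3.1) and (W2), there is $(x_0,\xi)\in\mathrm{WF}(v)$ with $x_0\in O$. Then $(x_0,-\xi)\notin V^+$. Choose a closed conic neighbourhood $C$ of $\xi$ and a real cutoff $\chi$, supported in $O$ with $\chi(x_0)\ne0$, such that $\operatorname{supp}\chi\times(-C)$ misses $V^+$.

Since $(x_0,\xi)\in\mathrm{WF}(v)$, there are a member $\mathsf e$ of a real frame, an integer $k$, and $\eta_j\in C$ with $\lambda_j=|\eta_j|\to\infty$, such that
$$g_j=\chi e^{i\eta_j\cdot x}\mathsf e\qquad\text{satisfies}\qquad\|v(\bar g_j)\|\ge\lambda_j^{-k}.$$
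By (W1), $v(g_j)$ is negligible. For large $j$ we therefore have
$$-s\gamma(g_j,g_j)=\|v(\bar g_j)\|^2-s\|v(g_j)\|^2\ge\tfrac12\lambda_j^{-2k}.$$

Put $f_j=|\gamma(g_j,g_j)|^{-1/2}g_j$. This sequence is tempered, and $v(f_j)$ is negligible. So is $\gamma(\bar f_j,f_j)=(1-s)\langle v(\bar f_j),v(f_j)\rangle$. Finally, $\gamma(h,f_j)$ is negligible by (L1) and integration by parts. ∎

**Lemma 3.4.** *Fix a nonempty open $O$, elements $A\in\mathcal U$ and $h\in\mathcal D$, and $\varepsilon>0$. Let $\mathscr O(O,A,h,\varepsilon)$ be the set of Hadamard states for which, in their own GNS representation,*
$$\|\pi(A)\Phi(g-h)\Omega\|<\varepsilon\quad\text{for some }g\in\mathcal D(O).$$
*This set is open. Every neighbourhood of any $\omega\in\mathrm{Had}$ contains a state $\omega_T\in\mathscr O(O,A,h,\varepsilon)$, with $T$ a finite rank Bogoliubov map.*

*Proof.* Openness follows from the continuity of evaluations. Take $f_j$ from Lemma 3.3 and define
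$$\Xi_jg=-s\big(\gamma(f_j,g)h-\gamma(h,g)f_j\big)+\big(\gamma(\bar f_j,g)\bar h-\gamma(\bar h,g)\bar f_j\big).$$
Each of the two terms is skew-adjoint for $\gamma$, and conjugation interchanges them. Thus $T=\exp(t\Xi_j)$ is a finite rank Bogoliubov map for real $t$. By Lemma 3.3,
$$\Xi_jf_j-h\quad\text{is negligible.}\tag{3.4}$$

The $\gamma$-Gram matrix of $(b_1,\dots,b_4)=(f_j,\bar f_j,h,\bar h)$ is bounded in $j$. Summing the exponential series gives, for $0<t\le1$,
$$T=1+t\Xi_j+t^2\sum_{k,l}d_{kl}\,\gamma(b_l,\cdot)\,b_k,\tag{3.5}$$
with $d_{kl}$ bounded uniformly in $j$ and $t$.

Write $O(t\lambda_j^*)$ for a quantity each of whose seminorms is at most $Ct\lambda_j^L$. The constants $C,L$ may depend on the seminorm, but not on $j$ or $t$.

*The state changes little.* By (3.5) and Lemma 3.1, both $\rho=w\circ T^{\otimes2}-w$ and $u_n^\omega\circ T^{\otimes n}-u_n^\omega$ are smooth and $O(t\lambda_j^*)$. Apply (3.3) to $\omega_T$, with $u'_n=u_n^\omega\circ T^{\otimes n}$. This gives the first of the estimates
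$$u_n^{\omega_T}-u_n^\omega=O(t\lambda_j^*),\qquad \alpha_TA-A=O(t\lambda_j^*).\tag{3.6}$$
The second is immediate from (3.5).

*The test section $t^{-1}f_j$ imitates $h$.* By (3.4) and (3.5),
$$T(t^{-1}f_j-h)=t^{-1}f_j+r_j,\qquad r_j=(\Xi_jf_j-h)+O(t\lambda_j^*).\tag{3.7}$$
The GNS representation of $\omega_T$ is $\pi\circ\alpha_T$. For $g=t^{-1}f_j$, the norm we must make small is therefore at most
$$\|\pi(\alpha_TA)\Phi(r_j)\Omega\|+t^{-1}\|\pi(\alpha_TA)\Phi(f_j)\Omega\|.\tag{3.8}$$
By (2.1), the first term is at most $C\|\alpha_TA\|_m\|r_j\|_m$ for a fixed $m$.

The given neighbourhood of $\omega$ involves only finitely many seminorms. Choose $N$ larger than all exponents $L$ that occur in (3.6) and (3.7) for these seminorms and for $\|\cdot\|_m$. Put $t=\lambda_j^{-N}$. Then $\omega_T$ lies in the neighbourhood for large $j$, and the first term of (3.8) tends to zero.

The square of the second term is at most
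$$\lambda_j^{2N}\,\|\Phi(f_j)\Omega\|\;\|\pi(\alpha_T(A^*A))\Phi(f_j)\Omega\|.$$
The last factor is polynomially bounded by (2.1), and the middle factor is negligible. So this term also tends to zero. ∎

### 3.3 Proofs of Theorems 3.2 and A

Fix a countable base $\mathcal B$ of nonempty open sets, with $M\in\mathcal B$. Choose a countable set $Q\subset\mathcal D$ such that $Q\cap\mathcal D(O)$ is sequentially dense in $\mathcal D(O)$ for each $O\in\mathcal B$. In every GNS representation, the monomials in $Q$ applied to $\Omega$ span a dense subspace.

A state is therefore Reeh–Schlieder exactly when
$$\inf_{A\in\mathcal A(O)}\omega\big((A-B)^*(A-B)\big)=0$$
for all $O\in\mathcal B$ and all monomials $B$ in $Q$. This is a $G_\delta$ condition.

By Lemma 3.4 and Baire's theorem, a dense set of states in $\mathscr S$ lie in all the sets $\mathscr O(O,A,h,1/k)$, where $O\in\mathcal B$, $h\in Q$, $k\ge1$, and $A$ is a monomial in $Q$ (possibly $1$). We show that every such state is Reeh–Schlieder.

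Fix $O\in\mathcal B$ and put $\mathcal H_O=\overline{\pi(\mathcal A(O))\Omega}$. We claim that
$$\Phi(h_1)\cdots\Phi(h_n)\Omega\in\mathcal H_O\qquad(h_1,\dots,h_n\in Q).$$
We use induction on $n$ and, for fixed $n$, on the number $k$ of factors with $h_i\notin\mathcal D(O)$. The case $k=0$ is trivial.

Let $k\ge1$. By (3.1) and the induction on $n$, permuting the factors changes the vector only by a sign and an element of $\mathcal H_O$. So we may assume $h_n\notin\mathcal D(O)$. By the choice of state, the vector is a limit of vectors
$$\Phi(h_1)\cdots\Phi(h_{n-1})\Phi(g)\Omega,\qquad g\in\mathcal D(O).$$
By continuity we may take $g\in Q\cap\mathcal D(O)$. These vectors lie in $\mathcal H_O$ by the induction on $k$. This proves the claim and Theorem 3.2. ∎

To deduce Theorem A, note that its three classes are invariant under Bogoliubov automorphisms. Quasifree states form a closed subset of $\mathrm{Had}$. It remains to see that the pure ones form a $G_\delta$.

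For a quasifree state, let $\mathcal K$ be the Hilbert space obtained from $\mathcal D$ with the seminorm $(\|\Phi(f)\Omega\|^2+\|\Phi(\bar f)\Omega\|^2)^{1/2}$. Define $0\le S\le1$ on $\mathcal K$ by $(f,Sf)=\|\Phi(f)\Omega\|^2$. The state is pure exactly when $S$ is a projection [15, 16]. Minimizing a quadratic form gives
$$(f,S(1-S)f)=\inf_{g\in\mathcal D}\Big(\|\Phi(g)\Omega\|^2+\|\Phi(\bar f-\bar g)\Omega\|^2\Big).$$
The right side is upper semicontinuous in the state. Purity means that it vanishes for all $f\in Q$, which is a $G_\delta$ condition.

Finally, pure quasifree Hadamard states of the Klein–Gordon field exist on every globally hyperbolic spacetime ([17]; see also [8]). Quasifree Hadamard states of the Dirac field exist by [18]. This proves Theorem A. ∎

**Von Neumann algebras.** In a quasifree Klein–Gordon state, polynomial vectors are derivatives of Weyl vectors. So the quasifree states of Theorem A are cyclic for every local von Neumann algebra. By locality they are separating whenever the region has nonempty open causal complement. One Hadamard state thus supplies modular operators for all these regions at once.

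**The exceptional states are also dense.** Consider the Klein–Gordon field, and let $v\ne0$ be a smooth real solution that vanishes on a nonempty open set $O$. Let $\beta$ be the shift $\Phi\mapsto\Phi+v$. For any $\omega\in\mathrm{Had}$, the Hadamard states
$$\omega^\varepsilon=(1-\varepsilon)\omega+\varepsilon\,\omega\circ\beta,\qquad 0<\varepsilon<1,$$
tend to $\omega$ as $\varepsilon\to0$. The nonzero functional $\omega-\omega\circ\beta$ is bounded in the GNS norm of $\omega^\varepsilon$ and vanishes on $\mathcal A(O)$. Hence $\omega^\varepsilon$ is not Reeh–Schlieder. So the dense $G_\delta$ in Theorem A(1) has empty interior.

## 4. Wightman fields

### 4.1 Hypotheses

Let $\omega$ be any state on $\mathcal U$. Let $D\subset\mathcal H$ be the completion of $D_0$ in the graph topology, defined by the seminorms $\|\pi(A)\psi\|$. The representation $\pi$ extends to $D$. Put $\omega^\psi(A)=\langle\psi,\pi(A)\psi\rangle$.

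**(M)** For every $\psi\in D_0$, we have $\mathrm{WF}(\Phi(\cdot)\psi)\subset V^+$.

**(S)** For each $p$ in a dense subset of $M$ there are a chart centred at $p$, a real smooth section $\mathsf e$ near $p$, and numbers $N_j>0$ with the following property. For scalar $f\in C_0^\infty(\mathbb R^d)$ and large $j$, put $\Phi_j(f)=N_j\Phi(f(2^j\cdot)\mathsf e)$. Then
$$\Phi_j(f)\Phi_j(g)\psi\longrightarrow W(f,g)\psi\quad\text{weakly, for all }f,g\text{ and all }\psi\in D_0,$$
where $W$ is a bidistribution that is not a polynomial.

**(F)** For every $n$ there is $k_n$ such that, for all $\psi\in D_0$,
$$p_n(\psi):=\sup\{\|\pi(A)\psi\|:A\in\mathcal U_n,\ \|A\|_{k_n}\le1\}<\infty.$$

The microlocal spectrum condition of Brunetti, Fredenhagen and Köhler [4] passes from $\Omega$ to all of $D_0$ [10, §3.1.1]. It therefore implies (M), by (W2). In that case the $\Gamma_n$ in Theorem B can be taken to be the closures of their cones.

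Condition (S) is a scaling limit condition in the sense of Fredenhagen and Haag [19]. It says that the rescaled two-point function of one field component has a nontrivial state-independent limit, and that its rescaled four-point functions stay bounded. Anomalous dimensions and logarithmic corrections are allowed.

Some such nondegeneracy is necessary. Multiplying a free field by a smooth real function that vanishes on $O$ preserves (M), (F) and locality, but makes $\mathcal A(O)$ act by scalars.

Condition (F) says that the distributional order of the correlation functions can be bounded independently of the vector.

### 4.2 Asymptotic annihilation operators

**Lemma 4.1.** *Assume (M) and (S), and let $O$ be nonempty and open. With $\lambda_j=2^j$, there is a tempered sequence $f_j\in\mathcal D(O)$ such that, for every $\psi\in D_0$,*
$$\Phi(f_j)\psi\ \text{ is negligible},\qquad \Phi(f_j)\Phi(\bar f_j)\psi\to\psi\ \text{ weakly}.\tag{4.1}$$

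*Proof.* Take $p\in O$ as in (S). Dilate the chart by a power of $2$ and shift the index $j$, so that the closed unit ball lies in $O$ and in the domain of $\mathsf e$. Then $\Phi_j(f)$ is defined for all $j\ge0$ and all $f$ supported in $\{|x|\le2^j\}$.

*Step 1: growth of $N_j$.* The form $W(\bar f,f)=\lim\|\Phi_j(f)\Omega\|^2$ is nonnegative and not identically zero. Choose $f$ where it is positive. Then
$$\frac{N_{j+1}}{N_j}=\frac{\|\Phi_{j+1}(f(\cdot/2))\Omega\|}{\|\Phi_j(f)\Omega\|}$$
converges. So $N_{j+1}\le bN_j$ for some $b\ge1$ and all $j$.

*Step 2: extension to Schwartz functions.* Fix $\psi\in D_0$. By the uniform boundedness principle for bilinear maps on Fréchet spaces, there are $C,m$ with
$$\|\Phi_j(f)\Phi_j(g)\psi\|\le C\|f\|_m\|g\|_m$$
for all $j$ and all $f,g$ supported in the unit ball.

If $f,g$ are supported in $\{|x|\le2^l\}$ with $l\le j$, use the identity
$$\Phi_j(f)=(N_j/N_{j-l})\,\Phi_{j-l}(f(2^l\cdot)).$$
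It gives the same bound with an extra factor $(2^mb)^{2l}$. Summing over a dyadic partition of unity, we obtain a Schwartz norm $|\cdot|$, independent of $j$, with
$$\|\Phi_j(f)\Phi_j(g)\psi\|\le |f|\,|g|\qquad\text{for }f,g\text{ supported in }\{|x|\le2^j\}.$$

Thus $W$ is a tempered distribution. Let $\chi$ be a real cutoff supported in the unit ball and equal to $1$ near $0$. For Schwartz $f$ we have $\chi(2^{-j}\cdot)f\to f$ in $\mathcal S$. Approximation by compactly supported functions now gives
$$\Phi_j\big(\chi(2^{-j}\cdot)f\big)\,\Phi_j\big(\chi(2^{-j}\cdot)g\big)\psi\to W(f,g)\psi\quad\text{weakly}\qquad(f,g\in\mathcal S).\tag{4.2}$$

*Step 3: negative frequencies.* Put $C_p=V_p^+\cup\{0\}$. Let $\mathcal S_-$ consist of the functions
$$f(x)=\int e^{-i\eta\cdot x}a(\eta)\,d\eta,\qquad a\in C_0^\infty(\mathbb R^d\setminus C_p).$$
Given such an $f$, choose the support of $\chi$ so small that $\operatorname{supp}\chi\times\mathbb R_+\operatorname{supp}a$ misses $V^+$. Put
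$$f_j=N_j\,\chi\, f(2^j\cdot)\,\mathsf e .$$
This sequence is tempered by Step 1. By (M) and (W1), $\Phi(f_j)\psi$ is negligible for each $\psi\in D_0$. Hence (4.2) gives $W(\bar f,f)=0$, and also
$$\Phi(f_j)\Phi(\bar f_j)\psi\to W(f,\bar f)\psi\quad\text{weakly}.$$

It remains to find $f\in\mathcal S_-$ with $W(f,\bar f)>0$ and normalize it. Suppose there is none. Then the seminorm $W(\bar g,g)^{1/2}$ vanishes on the sum of $\mathcal S_-$ and its complex conjugate. Since $C_p\cap(-C_p)=\{0\}$, this sum contains every $g$ with $\hat g\in C_0^\infty(\mathbb R^d\setminus0)$. By Cauchy–Schwarz, $\hat W$ is supported at the origin. So $W$ is a polynomial, contrary to (S). ∎

### 4.3 Genericity

Call a Baire space $X$ with $D_0\subset X\subset D$ *admissible* if:

- $D_0$ is dense in $X$;
- $A\mapsto\pi(A)\Omega$ is continuous from each $\mathcal U_r$ to $X$;
- each $\pi(A)$ is continuous from $X$ to $\mathcal H$.

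For example, let $X$ be any Fréchet space between $D_0$ and $D$ that is continuously embedded in $\mathcal H$ and contains $D_0$ densely. Then $X$ is admissible, by the closed graph theorem.

**Theorem 4.2.** *Assume (M) and (S). In every admissible space $X$, the vectors that are cyclic for $\pi(\mathcal A(O))$ for all nonempty open $O$ form a dense $G_\delta$.*

*Proof.* For $O\in\mathcal B$ and $\psi\in X$, let $P_O(\psi)$ be the projection onto $\overline{\pi(\mathcal A(O))\psi}$. For $\eta\in\mathcal H$, the function
$$d_{O,\eta}(\psi)=\|\eta-P_O(\psi)\eta\|=\inf_{A\in\mathcal A(O)}\|\eta-\pi(A)\psi\|$$
is upper semicontinuous on $X$ and $1$-Lipschitz in $\eta$. Since $\mathcal H$ is separable, the set in the theorem is a $G_\delta$.

The discontinuities of an upper semicontinuous real function form a meagre set. So, by separability again, there is a dense set of $\psi$ at which all $d_{O,\eta}$ are continuous. Fix such a $\psi$, and suppose $P_O(\psi)\eta=0$. We must show that $\eta=0$.

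Let $\varphi=\pi(B)\Omega\in D_0$, and take $f_j$ from Lemma 4.1. Weakly convergent sequences are bounded, so
$$c=\sup_j\|\Phi(f_j)\Phi(\bar f_j)\varphi\|<\infty .$$
Let $\delta>0$. Since $\|P_O(\psi')\eta\|^2=\|\eta\|^2-d_{O,\eta}(\psi')^2$, there is an open neighbourhood $U$ of $\psi$ with
$$\|P_O(\psi')\eta\|<\delta\qquad(\psi'\in U).$$

Choose $\psi_0=\pi(G)\Omega\in U$. Choose $r$ so that $\mathcal U_r$ contains $G$ and all $\bar f_j\otimes B$. The preimage of $U$ in $\mathcal U_r$ contains a $\|\cdot\|_m$-ball about $G$, for some $m$. Since $f_j$ is tempered, there is $N$ with $\lambda_j^{-N}\|\bar f_j\otimes B\|_m\to0$. Hence
$$\psi_j=\psi_0+\lambda_j^{-N}\Phi(\bar f_j)\varphi\in U$$
for large $j$. The vector
$$v_j=\lambda_j^N\Phi(f_j)\psi_j=\lambda_j^N\Phi(f_j)\psi_0+\Phi(f_j)\Phi(\bar f_j)\varphi$$
lies in the range of $P_O(\psi_j)$. Therefore $|\langle\eta,v_j\rangle|\le\delta\|v_j\|$.

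By (4.1), $v_j\to\varphi$ weakly and $\limsup\|v_j\|\le c$. So $|\langle\eta,\varphi\rangle|\le\delta c$. The constant $c$ does not depend on $\delta$. Thus $\eta$ is orthogonal to $D_0$, and $\eta=0$. ∎

### 4.4 Proof of Theorem B

We construct an admissible space in which all vectors satisfy the wave front bounds.

Since $\Gamma_n$ is closed, the condition $\mathrm{WF}(v)\subset\Gamma_n$ is equivalent to the finiteness of countably many seminorms
$$q(v)=\sup_{\eta\in C}(1+|\eta|)^N|v(\chi e^{-i\eta\cdot x}\mathsf e)|.$$
Here $\operatorname{supp}\chi\times C$ misses $\Gamma_n$, and the cutoffs and frames are on $M^n$. Put
$$Y=\{\psi\in D:\ p_n(\psi)<\infty\text{ and }\mathrm{WF}(\omega_n^\psi)\subset\Gamma_n\text{ for all }n\}.$$
Finiteness of the $p_n$ ensures that the $\omega_n^\psi$ are distributions. Give $Y$ the countably many pseudometrics $p_n(\psi-\psi')$ and $q(\omega_n^\psi-\omega_n^{\psi'})$. Then each $\pi(A)$ is continuous from $Y$ to $\mathcal H$.

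*The space $Y$ is complete.* A Cauchy sequence in $Y$ converges in the graph topology to some $\psi\in D$. Each pseudometric is a supremum of functions that are continuous in the graph topology. Passing to the limit in the Cauchy estimates shows that $\psi\in Y$ and that the sequence converges in $Y$.

*The maps $\mathcal U_r\to Y$ are continuous.* The seminorm $G\mapsto p_n(\pi(G)\Omega)$ on $\mathcal U_r$ is lower semicontinuous and, by (F), finite. It is therefore continuous. Next,
$$(G,G')\mapsto q\big(\omega(G^*\otimes\,\cdot\,\otimes G')\big)$$
is the supremum of the moduli of a family of continuous sesquilinear forms. It is finite by the hypothesis on $\Gamma_n$ and polarization. By uniform boundedness it is at most $C\|G\|_m\|G'\|_m$ for some $C,m$. This gives continuity for the remaining pseudometrics.

The closure $X$ of $D_0$ in $Y$ is therefore admissible. By Theorem 4.2, the vectors that are cyclic for all regions are dense in $X$, and hence in $\mathcal H$. For each of them, $\omega^\psi/\|\psi\|^2$ is a Reeh–Schlieder state with the required wave front sets. ∎

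**Example.** Every Hadamard state of the four-dimensional Klein–Gordon field satisfies the hypotheses. All nonzero vectors in $D_0$ define Hadamard states [10, §3.1.2], which gives (M). The expansion (3.2) then gives (F). It also gives (S) with $N_j=2^{3j}$, because $w$ scales to the massless vacuum two-point function [20] and the smooth terms scale to zero. So the GNS vector of any such state is a norm limit of vectors that define Reeh–Schlieder Hadamard states.

## 5. Failure of the timelike tube theorem

We prove Theorem C. As in the constructions of Pliś and Miller [21] and of Alinhac and Baouendi [13], we glue modes of increasing frequency in layers that accumulate at $x=0$. The modes oscillate in null directions, so their decay costs only a very small change of metric. The gluing error can also be absorbed into the metric, because the gradient of the real solution does not vanish where the error occurs.

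Use the coordinates $p=t+y$, $q=t-y$, $x$, $z$. The flat wave operator is $\Box=4\partial_p\partial_q-\partial_x^2-\partial_z^2$. Let $k\ge k_0$, with $k_0$ large. Put $\theta_k=p$ for even $k$ and $\theta_k=q$ for odd $k$, and set
$$\nu_k=8^k,\qquad\sigma_k=1/x-k\quad(x>0).$$
All constants below are independent of $k$ and $k_0$.

**Step 1: amplitudes.** Choose a smooth function $F$ with $F'\ge1$ and
$$F(\sigma)=1+\sigma,\qquad F(1+\sigma)=4+5\sigma\qquad(|\sigma|\le\tfrac13).$$
This is possible because $F(\frac23)-F(\frac13)=1>\frac13$. For $-\frac13\le\sigma_k\le\frac43$, define $a_k(x)=\exp(-4^kF(\sigma_k))$. Then
$$a_k\le e^{-\frac23 4^k},\qquad \frac{a_k'}{a_k}\ge1,\qquad \frac{a_k}{a_{k-1}}=e^{4^{k-1}\sigma_k}\ \text{ when }|\sigma_k|\le\tfrac13.\tag{5.1}$$
Each derivative of $a_k''/a_k$ is $O(k^L16^k)$, with $L$ depending on the order.

**Step 2: exact modes.** Choose $\rho\in C_0^\infty(-\frac13,\frac43)$ equal to $1$ on $[-\frac14,\frac54]$. For $i=0,1$, put
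$$h_i(x)=\sum_{k\ge k_0,\ k\equiv i\ (2)}\rho(\sigma_k)\,\nu_k^{-2}\Big(m^2-\frac{a_k''}{a_k}\Big),$$
and put $h_i=0$ for $x\le0$. The terms in each sum have disjoint supports, and each derivative of the $k$-th term is $O(k^L4^{-k})$. So $h_i$ is smooth, and it tends to zero in every $C^n$ norm as $k_0\to\infty$.

Let $\mathcal L=\Box+h_0\partial_p^2+h_1\partial_q^2+m^2$. For $i\equiv k \pmod 2$,
$$\mathcal L\big(a(x)\cos\nu_k\theta_k\big)=\big(-a''+(m^2-\nu_k^2h_i)a\big)\cos\nu_k\theta_k.\tag{5.2}$$
This vanishes for $a=a_k$ when $-\frac14\le\sigma_k\le\frac54$.

**Step 3: gluing.** Choose $\chi\in C_0^\infty(-\frac14,\frac54)$ equal to $1$ near $[-\frac15,\frac65]$, and put $A_k=\chi(\sigma_k)a_k$. We make one exception: for $x\ge1/k_0$, continue $A_{k_0}$ as the solution of the linear ordinary differential equation that makes (5.2) vanish. Define
$$u=\sum_{k\ge k_0}A_k(x)\cos\nu_k\theta_k\quad(x>0),\qquad u=0\quad(x\le0).$$

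For $k>k_0$, the derivatives of order $n$ of the $k$-th term are $O(C_n^ke^{-\frac23 4^k})$. So $u$ is smooth. For all $x>0$ outside a discrete set, some $A_k(x)$ is nonzero. The cosines are linearly independent, so $\operatorname{supp}u=\{x\ge0\}$.

From now on, gradients, divergences and norms are Euclidean in $(p,q,x)$. By (5.2),
$$\mathcal Lu=\sum_kb_k(x)\cos\nu_k\theta_k=\operatorname{div}Z,\qquad Z=\sum_k\nu_k^{-1}b_k(x)\sin(\nu_k\theta_k)\,\partial_{\theta_k}.$$
Here $b_k=-[\partial_x^2,\chi(\sigma_k)]a_k$ is supported in the interiors of the two slabs
$$-\tfrac14\le\sigma_k\le-\tfrac15,\qquad \tfrac65\le\sigma_k\le\tfrac54.$$
For $k=k_0$ only the second slab occurs. All these slabs are pairwise disjoint.

**Step 4: absorbing the error.** On a slab belonging to $b_k$ we have
$$u=A_k\cos\nu_k\theta_k+a_l\cos\nu_l\theta_l,$$
with $l=k-1$ on the first slab and $l=k+1$ on the second. By (5.1),
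$$a_k/a_l\le e^{-4^{k-1}/5},\qquad |\nabla(a_l\cos\nu_l\theta_l)|^2=a_l'^2\cos^2\nu_l\theta_l+\nu_l^2a_l^2\sin^2\nu_l\theta_l\ge a_l^2.$$

Put $\xi=\nabla u/a_l$ and $\zeta=Z/a_l$. For large $k_0$ we get $|\xi|\ge\frac12$. The derivatives of order at most $n$ are $O(C_n^k)$ for $\xi$, and $O(C_n^ke^{-4^{k-1}/5})$ for $\zeta$. These bounds are uniform in $p$ and $q$.

On each slab define the real symmetric matrix
$$B=-\frac{\zeta\xi^T+\xi\zeta^T}{|\xi|^2}+\frac{(\zeta\cdot\xi)\,\xi\xi^T}{|\xi|^4},$$
and put $B=0$ elsewhere. Then $B\xi=-\zeta$, so $B\nabla u=-Z$ everywhere.

The matrix $B$ vanishes near the boundary of each slab. Its derivatives of order at most $n$ are $O(C_n^ke^{-4^{k-1}/5})$, with new constants $C_n$. So $B$ is smooth, also across $x=0$, and it tends to zero in every $C^n$ norm as $k_0\to\infty$.

**Step 5: the metric.** In the coordinates $(p,q,x,z)$, put
$$G=\begin{pmatrix}h_0&2&0\\2&h_1&0\\0&0&-1\end{pmatrix}+B,\qquad g^{-1}=\begin{pmatrix}G&0\\0&-4/\det G\end{pmatrix}.$$
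For large $k_0$ this defines a smooth Lorentzian metric, as close to the Minkowski metric as required and equal to it for $x\le0$. Its determinant is constant, and $u$ does not depend on $z$. Therefore
$$(\Box_g+m^2)u=\operatorname{div}(G\nabla u)+m^2u=\mathcal Lu-\operatorname{div}Z=0.$$

For large $k_0$, all causal curves have coordinate speed at most $2$, and all curves of coordinate speed at most $\frac12$ are timelike. The level sets of $t$ are then Cauchy surfaces, so $g$ is globally hyperbolic.

**Step 6: the algebras.** The solution $u$ vanishes on the tube
$$O=\{|t|<2,\ (x+\tfrac1{16})^2+y^2+z^2<16^{-2}\}.$$
The curves
$$c_r(t)=\big(t,-\tfrac1{16}+r(1-t^2),0,0\big),\qquad |t|\le1,\quad 0\le r\le\tfrac18,$$
have speed at most $\frac14$ and common endpoints, and $c_0$ lies in $O$. These curves and their small variations show that the timelike envelope of $O$ contains a bounded open neighbourhood $O'$ of $(0,\frac1{16},0,0)$.

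Cut off the Cauchy data of $u$ at $t=0$ outside a large ball. This gives a spatially compact solution that equals $u$ on $O\cup O'$. Every such solution has the form $\Delta f$ with $f$ a real test function. Since $u\not\equiv0$ on $O'$, there is a real $f'\in C_0^\infty(O')$ with $\int uf'\,d\mathrm{vol}_g=\pi$.

Let $\mathsf W(\cdot)$ denote the Weyl operators. By the Weyl relations, $\mathsf W(f)$ commutes with $\mathsf W(h)$ for every real $h\in C_0^\infty(O)$, and it anticommutes with $\mathsf W(f')$. So in every nonzero representation, $\mathsf W(f')$ belongs to the von Neumann algebra of the envelope but not to that of $O$. This proves Theorem C. ∎

Theorem A applies to this spacetime. The Reeh–Schlieder property therefore holds there for generic Hadamard states, although unique continuation and the timelike tube theorem both fail.

## References

1. H. Reeh, S. Schlieder, *Bemerkungen zur Unitäräquivalenz von Lorentzinvarianten Feldern*, Nuovo Cimento 22 (1961), 1051–1068.
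2. R. M. Wald, *Correlations beyond the horizon*, Gen. Rel. Grav. 24 (1992), 1111–1116; quoted in [10, §5.1].
3. M. J. Radzikowski, *Micro-local approach to the Hadamard condition in quantum field theory on curved space-time*, Commun. Math. Phys. 179 (1996), 529–553.
4. R. Brunetti, K. Fredenhagen, M. Köhler, *The microlocal spectrum condition and Wick polynomials of free fields on curved spacetimes*, Commun. Math. Phys. 180 (1996), 633–652.
5. R. Verch, *Antilocality and a Reeh–Schlieder theorem on manifolds*, Lett. Math. Phys. 28 (1993), 143–154.
6. A. Strohmaier, *The Reeh–Schlieder property for quantum fields on stationary spacetimes*, Commun. Math. Phys. 215 (2000), 105–118.
7. A. Strohmaier, R. Verch, M. Wollenberg, *Microlocal analysis of quantum fields on curved space-times: analytic wave front sets and Reeh–Schlieder theorems*, J. Math. Phys. 43 (2002), 5514–5530.
8. C. Gérard, M. Wrochna, *Analytic Hadamard states, Calderón projectors and Wick rotation near analytic Cauchy surfaces*, Commun. Math. Phys. 366 (2019), 29–65.
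9. A. Strohmaier, E. Witten, *Analytic states in quantum field theory on curved spacetimes*, arXiv:2302.02709 (the question is in §1); *The timelike tube theorem in curved spacetime*, Commun. Math. Phys. 405 (2024), 153.
10. J. A. (K.) Sanders, *Aspects of locally covariant quantum field theory*, PhD thesis, University of York, 2008, arXiv:0809.4828.
11. K. Sanders, *On the Reeh–Schlieder property in curved spacetime*, Commun. Math. Phys. 288 (2009), 271–285, arXiv:0801.4676.
12. C. Dappiaggi, *Remarks on the Reeh–Schlieder property for higher spin free fields on curved spacetimes*, arXiv:1102.5270.
13. S. Alinhac, M. S. Baouendi, *A non uniqueness result for operators of principal type*, Math. Z. 220 (1995), 561–568.
14. J. Dixmier, O. Maréchal, *Vecteurs totalisateurs d'une algèbre de von Neumann*, Commun. Math. Phys. 22 (1971), 44–50.
15. B. S. Kay, R. M. Wald, *Theorems on the uniqueness and thermal properties of stationary, nonsingular, quasifree states on spacetimes with a bifurcate Killing horizon*, Phys. Rep. 207 (1991), 49–136.
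16. H. Araki, *On quasifree states of CAR and Bogoliubov automorphisms*, Publ. RIMS 6 (1970/71), 385–442.
17. S. A. Fulling, F. J. Narcowich, R. M. Wald, *Singularity structure of the two-point function in quantum field theory in curved spacetime, II*, Ann. Phys. 136 (1981), 243–272.
18. S. Murro, D. Volpe, *Intertwining operators for symmetric hyperbolic systems on globally hyperbolic manifolds*, Ann. Global Anal. Geom. 59 (2021), 1–25; C. Gérard, T. Stoskopf, *Hadamard states for quantized Dirac fields on Lorentzian manifolds of bounded geometry*, arXiv:2108.11630, §7.
19. K. Fredenhagen, R. Haag, *Generally covariant quantum field theory and scaling limits*, Commun. Math. Phys. 108 (1987), 91–115.
20. H. Sahlmann, R. Verch, *Microlocal spectrum condition and Hadamard form for vector-valued quantum fields in curved spacetime*, Rev. Math. Phys. 13 (2001), 1203–1246.
21. A. Pliś, *On non-uniqueness in Cauchy problem for an elliptic second order differential equation*, Bull. Acad. Polon. Sci. 11 (1963), 95–100; K. Miller, *Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients*, Arch. Rational Mech. Anal. 54 (1974), 105–117.
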